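\documentclass[11pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sP}{\mathsf P}
\newcommand{\sU}{\mathsf U}
\newcommand{\rmd}{\mathrm d}
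\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{On stochastic acceleration of a quantum particle\\ in a Markov modulated potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long-time behaviour of a quantum particle on $\RR^d$, $d\ge1$, in a bounded random potential of arbitrary strength that is modulated by a reversible Markov process. The mean momentum distribution, rescaled by $t^{1/4}$, converges in total variation to a density proportional to $\exp(-|p|^4/2\sigma^2)$ with explicit $\sigma^2$. This gives exact asymptotics for all mean square Sobolev norms. The root mean square displacement is of exact order $t^{5/4}$ for $d=1$ and $t^{9/8}$ for $d\ge2$, so the motion is faster than ballistic.\\
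The proofs use a closed linear equation for the Wigner function localized at the state of the modulator, together with new weighted moment bounds for this equation.
\end{abstract}

\section{Introduction}

Let $J=(J_t)_{t\ge0}$ be a stationary Markov process on a space on which $\RR^d$ acts by shifts $\tau_x$, and let $v$ be a bounded function on that space. A quantum particle in the \emph{Markov modulated potential} $V(x,t)=v(\tau_xJ_t)$ is described by the solution of
\begin{equation}\label{eq:SE}
\ii\partial_t\psi_t=-\Delta\psi_t+V(\cdot,t)\psi_t,\qquad \psi_0\in L^2(\RR^d),\quad \|\psi_0\|=1.
\end{equation}
The mathematical study of such equations goes back to Pillet \cite{Pil}. Energy is not conserved, and the particle is expected to gain kinetic energy without bound. This effect is called \emph{stochastic acceleration}.

On heuristic grounds, Golubovi\'c, Feng and Zeng \cite{GFZ} predicted that for $d\ge2$ the kinetic energy in a time-dependent random potential grows like $t^{1/2}$ and the displacement like $t^{9/8}$. For $d=1$ they obtained $t^{2/5}$ and $t^{6/5}$. The exponents depend on the regularity of the potential in time: for smooth potentials the energy is expected to grow like $t^{2/5}$ in every dimension, see \cite{Ros,ADLP}. Faster than ballistic spreading has been observed in optics \cite{LKFS}. To our knowledge, no such growth law has been proved for a quantum particle on $\RR^d$ in a potential of fixed strength and positive correlation time.

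Several neighbouring cases are understood. If the potential is white noise in time, the model is exactly solvable. The energy then grows like $t$ and the displacement like $t^{3/2}$, see \cite{JK,FLM,HKOS}. On the lattice the kinetic energy is bounded, and Markov potentials produce diffusion \cite{KS,Sch}. In the limit of vanishing coupling, \eqref{eq:SE} leads to a linear Boltzmann equation on finite kinetic time intervals \cite{BPR}. For a Markov chain model of the classical motion see \cite{SD}.\\
The closest result that we know of is due to Erdo\u{g}an, Killip and Schlag \cite{EKS}. They work on the circle, with an even trigonometric polynomial multiplied by a Markov process, and show for sufficiently small coupling that the $H^s$-norm grows like $t^{s/4}$. Unboundedness of Sobolev norms under random forcing is shown in \cite{Ner}, and a recent account of this literature can be found in \cite{HSS}.

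In this paper we settle the question for reversibly modulated potentials, in every dimension and without a smallness condition. Under Assumption \ref{ass} below, and with $\sigma^2=\lim_{t\downarrow0}t^{-1}\EE[(V(0,t)-V(0,0))^2]$, we prove that
\[
t^{d/4}\,\EE\big[|\hat\psi_t(t^{1/4}P)|^2\big]\longrightarrow \mathrm{const}\cdot\exp\Big(-\frac{|P|^4}{2\sigma^2}\Big)\quad\text{in }L^1(\RR^d).
\]
Profiles of this type are known from Fokker--Planck models of stochastic acceleration \cite{BMWNA}. For Schwartz initial data we further show that
\[
\EE\big[\|\nabla\psi_t\|^2\big]\sim\frac{\Gamma(\frac d4+\frac12)}{\Gamma(\frac d4)}\sqrt{2\sigma^2t},\qquad
\EE\big[\||x|\psi_t\|^2\big]\asymp\begin{cases}t^{5/2},&d=1,\\ t^{9/4},&d\ge2.\end{cases}
\]
For $d\ge2$ these are the exponents of \cite{GFZ}. Our potentials are not differentiable in time in mean square, and the conjectured $t^{2/5}$ law for smooth potentials is not addressed.

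Our starting point is the method of Behme, Di Tella and Sideris \cite{BDS} for Markov modulated generalized Ornstein--Uhlenbeck processes. They multiply the process by the \emph{localization process}, the vector of indicators of the states of the modulator. The mixed moments then solve closed linear equations, and higher moments follow recursively. We do the same with the Wigner function, localizing at the environment seen from the particle. The resulting equation is a form of Pillet's formula \cite{Pil,KS} and is not itself new.\\
On the lattice this equation is analysed by perturbing an isolated eigenvalue. That is impossible here, since a momentum $p$ takes a time of order $|p|^4$ to change. The main new step is a family of weighted Lyapunov functionals. They show that, at any coupling, the dynamics is controlled by the collision form of the Boltzmann equation. The use of modified norms is taken from hypocoercivity theory \cite{Vil,DMS}, and its combination with Nash's argument \cite{Nash} from \cite{BDMMS}.

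Section \ref{S2} introduces the model and the localized Wigner function. In Section \ref{S3a} we bound its weighted moments, and in Section \ref{S3b} we compute their limits from a recursion. The results on momentum and position are stated and proved in Section \ref{S4}. Three technical proofs are deferred to Section \ref{S5}.

\section{Markov modulated potentials}\label{S2}

Inner products are linear in the second argument, $\jp p=(1+|p|^2)^{1/2}$, and $\hat\psi$ is the unitary Fourier transform. Constants $c,C\in(0,\infty)$ may change from line to line. They may depend on the model, on $\psi_0$ and on weight exponents, but never on time or on the scale $\lambda$.

\subsection{The Markovian component}

Let $(\Omega,\mu)$ be a standard probability space with a jointly measurable, measure preserving action $(\tau_x)_{x\in\RR^d}$. We write $g\circ\tau_x=\ee^{\ii x\cdot D}g$ for $g\in L^2(\mu)$, with $D$ self-adjoint. Let $J$ be a progressively measurable Markov process on $\Omega$ with $J_t\sim\mu$ for all $t$.

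\begin{ass}\label{ass}
The following conditions hold throughout.
\begin{enumerate}
\item[(i)] The transition semigroup of $J$ on $L^2(\mu)$ is $\ee^{-tA}$ with $A$ self-adjoint. It commutes with the shifts, and $A\ge a_0>0$ on the orthogonal complement of the constants.
\item[(ii)] The function $v$ is real and centred. The map $x\mapsto v(\tau_x\omega)$ is smooth, and each of its derivatives of order $\ge0$ is bounded uniformly in $(x,\omega)$.
\item[(iii)] The function $v$ lies in the domain of $A^{1/2}$. For $j=0,1$ the covariances $R_j(x)=\langle A^{j/2}v,A^{j/2}v\circ\tau_x\rangle$ are Schwartz functions, and $\int R_0(x)\,\rmd x>0$.
\end{enumerate}
\end{ass}

Note that $\sigma^2=2R_1(0)\in(0,\infty)$, and that the assumption is unaffected if $v$ is multiplied by a non-zero constant.

\begin{example}
(a) Take a centred stationary field with uniformly bounded derivatives whose covariance is a Schwartz function with positive integral. Replace it by an independent copy at rate $\gamma$. Then $A=\gamma$ on centred functions, and $R_1=\gamma R_0$.

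(b) Let $J_t(x)$ be the centred Gaussian field with covariance $\ee^{-|t|}\varrho(x)$, where $0\le\varrho\in C_c^\infty$ and $\varrho(0)=1$. Put $V(\cdot,t)=u*\tanh(J_t)$, with $u\in C_c^\infty$ and $\int u\neq0$. Then $A$ is the number operator, and $R_j=u*u(-\cdot)*\sum_l l^jc_l^2\varrho^l$, where the $c_l$ are the Hermite coefficients of $\tanh$. This potential has finite range of dependence in space.
\end{example}

Let $m(\rmd a,\rmd k)$ be the joint spectral measure of $v$ for $(A,D)$, so that $\|\phi(A,D)v\|^2=\int|\phi|^2\rmd m$. It is supported on $\{a\ge a_0\}$ and satisfies $\int a\,\rmd m=\sigma^2/2$. Since $v$ is real, $m$ is invariant under $k\mapsto-k$.

By (iii), $m=\rho_0(k)m_k(\rmd a)\rmd k$ with probability measures $m_k$. Here $\rho_0$ and $\rho_1(k)=\rho_0(k)\int a\,m_k(\rmd a)$ are Schwartz functions, and $\rho_0(0)>0$. For $k$ near $0$, Markov's inequality shows that $m_k$ gives mass at least $1/2$ to a fixed bounded interval. Hence there is $k_0\in(0,1]$ such that
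\begin{equation}\label{eq:kernel}
\frac{c\,\one_{\{|k|\le k_0\}}}{1+\nu^2}\le\rho_0(k)\int\frac{a}{a^2+\nu^2}\,m_k(\rmd a)\le\frac{C\rho_1(k)}{1+\nu^2},\qquad\nu\in\RR .
\end{equation}

\subsection{The localized Wigner function}

Duhamel's formula provides an adapted unitary propagator $\sU(t,s)$ for \eqref{eq:SE}. By (ii) it preserves the Schwartz space, with bounds on compact time intervals that do not depend on the path of $J$. Unless stated otherwise, $\psi_0$ is a normalized Schwartz function.

For two solutions $\psi',\psi$ the Wigner function
\[
\cW[\psi'_t,\psi_t](x,p)=(2\pi)^{-d}\int\ee^{-\ii p\cdot y}\,\psi'_t(x+\tfrac y2)\,\overline{\psi_t(x-\tfrac y2)}\,\rmd y
\]
solves, in integrated form,
\begin{equation}\label{eq:wigner}
(\partial_t+2p\cdot\nabla_x)\cW_t(x,\cdot)=-\ii\,\cV^{\tau_xJ_t}\cW_t(x,\cdot).
\end{equation}
The operator $\cV^\omega$ acts on functions of $p$. In the Fourier variable $y$ it is multiplication by $v(\tau_{y/2}\omega)-v(\tau_{-y/2}\omega)$.

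We call an adapted solution $(\cW_t)_{t\ge t_0}$ of \eqref{eq:wigner} \emph{admissible} if its Schwartz seminorms have deterministic bounds, locally uniformly in $t$. Its \emph{localization} at frequency $\xi\in\RR^d$ is
\[
W_t^\xi(\omega,p)=\int\ee^{-\ii\xi\cdot x}\,\EE\big[\cW_t(x,p)\,\big|\,J_t=\tau_{-x}\omega\big]\,\rmd x .
\]
Equivalently, for all bounded measurable $g$,
\begin{equation}\label{eq:loc}
\int\overline{g(\omega)}\,W^\xi_t(\omega,p)\,\mu(\rmd\omega)=\EE\Big[\int\ee^{-\ii\xi\cdot x}\,\overline{g(\tau_xJ_t)}\,\cW_t(x,p)\,\rmd x\Big].
\end{equation}
Indicator functions $g$ correspond to the coordinates of the localization process in \cite{BDS}.

For $n\in\RR$ let $\cH_n$ be the space of functions on $\Omega\times\RR^d$ with finite norm $\|U\|_n=\|\jp p^nU\|_{L^2(\mu\otimes\rmd p)}$. We omit the index $n=0$. The operators $A$ and $K=2p\cdot D$ commute with each other and with functions of $p$. The operator $(\cV U)(\omega,\cdot)=\cV^\omega U(\omega,\cdot)$ is self-adjoint on $\cH_0$. It is bounded on every $\cH_n$, because $\cH_n$ is a Sobolev space in the variable $y$. We set
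\[
L=A+\ii K+\ii\cV .
\]
As a bounded perturbation of a normal operator with non-positive real part, $-(L+2\ii\xi\cdot p)$ generates a $C_0$-semigroup on each $\cH_n$. The following closed equation is proved in Section \ref{S5}.

\begin{prop}\label{prop:closed}
The localization of an admissible solution satisfies
\[
W^\xi_t=\ee^{-(t-t_0)(L+2\ii\xi\cdot p)}\,W^\xi_{t_0},\qquad t\ge t_0 .
\]
\end{prop}

We call $U$ a \emph{regular solution with source $S$} if, in every $\cH_n$, it is continuously differentiable in time, takes values in the domain of $A+\ii K$, and satisfies $\dot U=-LU+S$. We use the standard facts \cite[Ch.~4]{Pazy} that the semigroup gives a regular solution for initial values in the domain of its generator, and that so does Duhamel's formula for a continuously differentiable source.

From now on $W^\xi$ is the localization of $\cW[\psi_t,\psi_t]$, and $W=W^0$. The initial value $W^\xi_0$ is a Schwartz function of $p$ alone. So $W^\xi$ is a regular solution with source $-2\ii\xi\cdot p\,W^\xi$, and
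\begin{equation}\label{eq:contr}
\tfrac{\rmd}{\rmd t}\|W_t^\xi\|^2=-2\|A^{1/2}W^\xi_t\|^2 .
\end{equation}
Let $\Pi$ denote integration with respect to $\mu$. Taking $g=1$ in \eqref{eq:loc} gives
\begin{equation}\label{eq:marg}
\Pi W^\xi_t(p)=\EE\big[\hat\psi_t(p+\tfrac\xi2)\,\overline{\hat\psi_t(p-\tfrac\xi2)}\big].
\end{equation}
In particular $f_t:=\Pi W_t=\EE[|\hat\psi_t|^2]$ is the mean momentum density.

\subsection{The collision form}

Let $\cR$ be $(A+\ii K)^{-1}$ on $\ker\Pi$ and zero on the range of $\Pi$. The operators $\cR$, $A^{1/2}\cR$, $A\cR$ and their adjoints are bounded on every $\cH_n$. Write
\[
\nabla_kh(p)=h(p+\tfrac k2)-h(p-\tfrac k2),\qquad \nu=2p\cdot k=|p+\tfrac k2|^2-|p-\tfrac k2|^2 .
\]
If $h$ depends on $p$ only, then
\begin{equation}\label{eq:Vh}
(\cV h)(\cdot,p)=-\big(\nabla_Dh(p)\big)v,
\end{equation}
where $\nabla_Dh(p)$ is the function $k\mapsto\nabla_kh(p)$ of the operator $D$. In particular $\Pi\cV\Pi=0$. We define the \emph{collision form}
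\[
\cE_n(g,h)=\iint\jp p^{2n}\frac a{a^2+\nu^2}\,\overline{\nabla_kg}\;\nabla_kh\;m(\rmd a,\rmd k)\,\rmd p,\qquad\cE_n(h)=\cE_n(h,h).
\]
By \eqref{eq:Vh} and the symmetry of $m$ in $k$,
\[
\cE_n(h)=\|A^{1/2}\cR\cV h\|_n^2=\|A^{1/2}\cR^*\cV h\|_n^2,\qquad \cE_0(g,h)=\langle\cV g,\cR\cV h\rangle .
\]

For a regular solution we write $U=h+w$ with $h=\Pi U$, and we put
\[
\cD_n(U)=\|A^{1/2}w\|_n^2+\cE_n(h)\ \ge\ a_0\|w\|_n^2 .
\]
Applying $\Pi$ and $\cR$ to the equation gives
\begin{equation}\label{eq:blocks}
\dot h=-\ii\Pi\cV w+\Pi S,\qquad \cR\dot w=-w-\ii\cR\cV w-\ii\cR\cV h+\cR S .
\end{equation}
Consequently $\tilde h:=h-\ii\Pi\cV\cR w$ satisfies, for all $g\in L^2(\RR^d)$,
\begin{equation}\label{eq:slow}
\langle g,\partial_t\tilde h\rangle=-\cE_0(g,h)-\langle\cR^*\cV g,\cV w+\ii S\rangle+\langle g,\Pi S\rangle .
\end{equation}

We need two Poincar\'e inequalities for the collision form, which are proved in Section \ref{S5}. For $d\ge2$ let $\sP$ be the average over rotations of $p$, and for $d=1$ let $\sP$ be the identity. Fix an even function $0\le\theta_0\in C_c^\infty(\{|p|<1\})$ with $\int p_1^2\theta_0\,\rmd p=1$. Put $\theta=p_1^2\theta_0$ and $\theta_\ell=\ell^{-d}\theta(\cdot/\ell)$.

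\begin{lem}\label{lem:poinc}
For $1\le\ell\le r$ and $n\ge0$,
\begin{align}
\int_{|p|\le r}|h-\theta_\ell*h|^2\,\rmd p&\le C\ell^2r^2\,\cE_0(h),\label{eq:P1}\\
\|h-\sP h\|^2_{n-3/2}&\le C\,\cE_n(h).\label{eq:P2}
\end{align}
\end{lem}

\section{Moments of the localized Wigner function}\label{S3}

\subsection{Bounds for the moments}\label{S3a}

Commuting the weight $\jp p^n$ with $\cV$ gains one power of $p$, which would only give the white noise rate $|p|\lesssim t^{1/2}$. The next proposition, proved in Section \ref{S5}, gains a second power. It also shows that the collision form is dissipated, however large $v$ is.

\begin{prop}\label{prop:lyap}
For every even integer $n\ge0$ there is a Hermitian form $\Phi_n$ on $\cH_n$, with $c\|U\|_n^2\le\Phi_n(U)\le C\|U\|_n^2$, such that every regular solution $U=h+w$ satisfies
\begin{equation}\label{eq:lyap}
\tfrac\rmd{\rmd t}\Phi_n(U)\le-c\,\cD_n(U)+C\,\one_{\{n>0\}}\|U\|_{n-2}^2+2\re\Phi_n(U,S).
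\end{equation}
The source term obeys
\begin{equation}\label{eq:src1}
|\Phi_n(U,S)|\le C\big(|\langle h,\Pi S\rangle_n|+|\langle h,\Pi S\rangle|+\|U\|_n\|S-\Pi S\|_n+\|w\|_n\|S\|_n\big).
\end{equation}
If $S=-2\ii\xi\cdot p\,U$, then moreover
\begin{equation}\label{eq:src2}
|\re\Phi_0(U,S)|\le C|\xi|\,\|h\|_1\|w\| .
\end{equation}
\end{prop}

Together with a Nash inequality, this yields bounds of the correct order.

\begin{theorem}\label{thm:bounds}
For all real $n\ge0$ and $t\ge0$,
\begin{equation}\label{eq:b1}
\|W_t\|_n^2\le C(1+t)^{(2n-d)/4},\qquad\int|p|^nf_t(p)\,\rmd p\le C(1+t)^{n/4},
\end{equation}
and for $t\ge1$,
\begin{equation}\label{eq:b2}
\int_t^{2t}\cD_n(W_s)\,\rmd s\le C\,t^{(2n-d)/4}.
\end{equation}
\end{theorem}

\begin{proof}
Fix an even $n>d/2$. Put $\varphi_j(t)=\Phi_j(W_t)$, $\lambda=(1+t)^{1/4}$ and $\Theta(t)=\sup_{s\le t}(1+s)^{d/4}\varphi_0(s)$. By \eqref{eq:lyap} and H\"older's inequality, $\dot\varphi_n\le C\varphi_n^{1-2/n}\varphi_0^{2/n}$. We integrate the resulting bound for the derivative of $\varphi_n^{2/n}$ and use $d/(2n)<1$. This gives
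\begin{equation}\label{eq:phin}
\varphi_n(t)\le C\big(1+\Theta(t)\big)\lambda^{2n-d}.
\end{equation}

As $f_t$ is a probability density, $\|\theta_\ell*f_t\|^2\le C\ell^{-d}$. Thus \eqref{eq:P1} implies, for $1\le\ell\le r$,
\[
\|f_t\|^2\le C\ell^2r^2\cE_0(f_t)+C\ell^{-d}+r^{-2n}\|f_t\|_n^2 .
\]
Let $N\ge1$ and $t\ge N^8$, and choose $\ell=\lambda/N^2$ and $r=N\lambda$. With \eqref{eq:phin} we obtain
\[
\varphi_0\le C_1N^{-2}(1+t)\,\cD_0(W_t)+\lambda^{-d}b(t),\qquad b(t):=C_1\big(N^{2d}+N^{-2n}(1+\Theta(t))\big),
\]
where $C_1$ does not depend on $N$. At times when $\lambda^d\varphi_0>2b(t)$, it follows from \eqref{eq:lyap} that
\[
(1+t)\,\dot\varphi_0\le-\frac{cN^2}{2C_1}\,\varphi_0 .
\]
For large $N$ the function $\lambda^d\varphi_0$ is therefore decreasing at such times. Since $b$ is non-decreasing, $\Theta(t)\le\max\{\Theta(N^8),2b(t)\}$. Enlarging $N$ so that $2C_1N^{-2n}\le1/2$ shows that $\Theta$ is bounded.

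This proves the first bound in \eqref{eq:b1} for $n=0$ and, by \eqref{eq:phin}, for all large even $n$. The other values follow from the inequality $\jp p^{2n}\le\lambda^{2n}+\lambda^{2n-2n'}\jp p^{2n'}$ for $n\le n'$. The second bound follows by applying the Cauchy--Schwarz inequality separately on $\{|p|\le\lambda\}$ and $\{|p|>\lambda\}$. Finally, integrating \eqref{eq:lyap} over $[t,2t]$ gives \eqref{eq:b2} for even $n$, and the same interpolation gives it for all $n$.
\end{proof}

\subsection{Explicit expressions for the limiting moments}\label{S3b}

For $\lambda\ge1$ and $T>0$ put
\[
F^\lambda_T(P)=\lambda^df_{\lambda^4T}(\lambda P),\qquad F^*_T(P)=c_T\exp\Big(-\frac{|P|^4}{2\sigma^2T}\Big),
\]
where $c_T$ makes $F_T^*$ a probability density. Under $F^*_T$, the variable $|P|^4$ has the Gamma distribution with shape $d/4$ and scale $2\sigma^2T$. Let $I\subset(0,\infty)$ be a compact interval. Theorem \ref{thm:bounds} and \eqref{eq:P2} with $n=3/2$ give, for large $\lambda$ and every $n$,
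\begin{equation}\label{eq:scaled}
\sup_{T\in I}\|F_T^\lambda\|_n\le C_{I,n},\qquad\int_I\|F^\lambda_T-\sP F_T^\lambda\|^2\,\rmd T\le \frac{C_I}{\lambda}.
\end{equation}

\begin{prop}\label{prop:limit}
For every $T>0$, $\sP F^\lambda_T\to F^*_T$ weakly in $L^2(\RR^d)$ as $\lambda\to\infty$.
\end{prop}

\begin{proof}
\emph{Step 1: Compactness.} Let $\mathsf m=a\,m(\rmd a,\rmd k)\,\rmd P$. For a function $F$ of $P$ set
\[
\partial^\lambda F(P,a,k)=\lambda^2\sgn(P\cdot k)\,\frac{F(P+\frac k{2\lambda})-F(P-\frac k{2\lambda})}{(a^2+4\lambda^2(P\cdot k)^2)^{1/2}} .
\]
By \eqref{eq:b2}, $\jp P^n\partial^\lambda F^\lambda$ is bounded in $L^2(\rmd T\otimes\mathsf m)$ over $I$, for every $I$ and $n$. Any sequence $\lambda\to\infty$ thus has a subsequence along which $F^\lambda\to F$ and $\partial^\lambda F^\lambda\to Z$ weakly in all these weighted spaces. For almost every $T$ the limit $F_T$ is a probability density. By \eqref{eq:scaled} and \eqref{eq:b1} it satisfies
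\begin{equation}\label{eq:init}
F_T=\sP F_T,\qquad\int|P|^nF_T\,\rmd P\le CT^{n/4}.
\end{equation}

Multiply $\partial^\lambda F^\lambda$ by $\sgn(P\cdot k)(\lambda^{-2}a^2+4(P\cdot k)^2)^{1/2}$ and pass to the limit. This shows that $k\cdot\nabla F_T=2(P\cdot k)Z$ in the sense of distributions, for almost all $(T,a,k)$. The values of $k$ in question span $\RR^d$, so $\nabla F_T$ is square integrable against every polynomial weight. It is parallel to $P$ by \eqref{eq:init}. Hence
\begin{equation}\label{eq:Z}
Z=\frac{P\cdot\nabla F_T}{2|P|^2},
\end{equation}
which does not depend on $(a,k)$.

\emph{Step 2: The limiting equation.} Let $G,H\in C_c^\infty(\RR^d)$ be real with $\nabla G(P)=2PH(P)$. Such functions $G$ are dense in the real range of $\sP$. For $g=G(\cdot/\lambda)$ we have
\[
\lambda^2\nabla_kg(p)=\int_{-1/2}^{1/2}(\nu+2s|k|^2)\,H\Big(\frac{p+sk}\lambda\Big)\rmd s .
\]
At $p=\lambda P$, the quotient $\lambda^2\nabla_kg/(a-\ii\nu)$ is therefore bounded by $C\jp k^2\one_{\{|P|\le C+|k|\}}$. It tends to $\ii H(P)$ whenever $P\cdot k\ne0$. By dominated convergence and \eqref{eq:Vh},
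\[
\partial^\lambda G\to H\ \text{ in }L^2(\mathsf m),\qquad\big\|\lambda^2\cR^*\cV g+\ii\,vH(\cdot/\lambda)\big\|=o(\lambda^{d/2}).
\]
The multiplier that defines $\cV$ is bounded by $C|y|$, so $\|\cV(vH(\cdot/\lambda))\|\le C\lambda^{d/2-1}$. It follows that
\[
\|\cR^*\cV g\|\le C\lambda^{d/2-2},\qquad\|\cV\cR^*\cV g\|=o(\lambda^{d/2-2}).
\]

Now integrate \eqref{eq:slow} for $U=W$ over $[\lambda^4T_0,\lambda^4T_1]$. By \eqref{eq:b1}, replacing $\tilde h$ by $h=f$ at the endpoints causes an error $O(\lambda^{-2})$. By \eqref{eq:b2}, the term containing $\cV w$ contributes $o(\lambda^{d/2-2})\cdot\lambda^2\cdot\lambda^{-d/2}=o(1)$. The integral of $\cE_0(g,f)$ equals $\iint\partial^\lambda G\,\partial^\lambda F^\lambda\,\rmd\mathsf m\,\rmd T$. Since $\int a\,\rmd m=\sigma^2/2$, we obtain
\begin{equation}\label{eq:weak}
\int G\,(F^\lambda_{T_1}-F^\lambda_{T_0})\,\rmd P\longrightarrow-\frac{\sigma^2}2\int_{T_0}^{T_1}\!\!\int HZ\,\rmd P\,\rmd T,\qquad0<T_0<T_1 .
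\end{equation}
The functions $T\mapsto\int GF^\lambda_T\,\rmd P$ are bounded and converge weakly. By \eqref{eq:weak} they converge at every $T$, to an absolutely continuous version of $\int GF_T\,\rmd P$. Its derivative is $-\frac{\sigma^2}2\int HZ\,\rmd P$. A radial cut-off and the weighted bounds extend this formula for the derivative to polynomials $G,H$.

\emph{Step 3: The moment recursion.} Let $M_j(T)=\int|P|^{4j}F_T\,\rmd P$. Take $G=|P|^{4j}$ and $H=2j|P|^{4j-2}$, insert \eqref{eq:Z}, and integrate by parts. This gives
\[
\dot M_j=\tfrac{\sigma^2}2\,j(4j-4+d)\,M_{j-1},\qquad j\ge1 .
\]
Here $M_0=1$, and $M_j(0+)=0$ by \eqref{eq:init}. Hence $M_j(T)=(2\sigma^2T)^j\,\Gamma(j+\frac d4)/\Gamma(\frac d4)$. The Gamma distribution is determined by its moments, so $|P|$ has the same law under $F_T$ and $F_T^*$. For $d\ge2$ this proves $F=F^*$.

For $d=1$ it identifies the even part of $F_T$. Let $M^-_j=\int P^{4j+3}F_T\,\rmd P$. The choice $G=P^{4j+3}$ gives $\dot M_0^-=0$ and $\dot M^-_j=\frac{\sigma^2}2j(4j+3)M^-_{j-1}$ for $j\ge1$. By \eqref{eq:init} all $M_j^-$ vanish. So the function $u\mapsto F_T(u^{1/4})-F_T(-u^{1/4})$ on $(0,\infty)$ has vanishing moments. It is bounded in modulus by $2F^*_T(u^{1/4})$, which decays exponentially. It is therefore zero, and again $F=F^*$.

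The limit does not depend on the subsequence. Thus $\int GF^\lambda_T\,\rmd P\to\int GF_T^*\,\rmd P$ for all $T$ and all $G$ as in Step 2. With \eqref{eq:scaled} this proves the claim.
\end{proof}

\section{Application to the Schr\"odinger equation}\label{S4}

\subsection{Momentum and kinetic energy}

Our first main result is a local limit theorem for the momentum.

\begin{theorem}\label{thm:mom}
Let Assumption \ref{ass} hold, and let $\psi_0\in L^2(\RR^d)$ be normalized. Then, as $t\to\infty$,
\begin{equation}\label{eq:main1}
t^{d/4}\,\EE\big[|\hat\psi_t(t^{1/4}\,\cdot\,)|^2\big]\longrightarrow F_1^*\quad\text{in }L^1(\RR^d).
\end{equation}
If $\psi_0$ is a Schwartz function, the convergence also holds in $L^2(\RR^d)$, and for every $s>0$
\begin{equation}\label{eq:main2}
\EE\big[\|(-\Delta)^{s/2}\psi_t\|^2\big]\sim\frac{\Gamma(\frac d4+\frac s2)}{\Gamma(\frac d4)}\,(2\sigma^2t)^{s/2}.
\end{equation}
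\end{theorem}

\begin{proof}
Let $\psi_0$ be a Schwartz function. We first show that
\begin{equation}\label{eq:strong}
\int_{1/2}^1\|F^\lambda_T-F^*_T\|^2\,\rmd T\to0 .
\end{equation}
By \eqref{eq:scaled} it suffices to do so on each ball $\{|P|\le r\}$ with $r\ge1$. For $\delta\in(0,1)$ write
\[
F^\lambda=(F^\lambda-\theta_\delta*F^\lambda)+\theta_\delta*(F^\lambda-\sP F^\lambda)+\theta_\delta*\sP F^\lambda .
\]
For large $\lambda$, \eqref{eq:P1} and \eqref{eq:b2} bound the space-time $L^2$-norm of the first term on the ball by $C\delta r$. The second term tends to zero by \eqref{eq:scaled}. The third tends to $\theta_\delta*F^*$ on the ball, by Proposition \ref{prop:limit} and dominated convergence. Letting $\delta\downarrow0$ proves \eqref{eq:strong}.

By \eqref{eq:contr}, $\|W_t\|$ is non-increasing. With \eqref{eq:b2} this gives, for $\varepsilon\in(0,1/2)$,
\[
\|F^\lambda_1\|^2\le\frac{\lambda^d}\varepsilon\int_{1-\varepsilon}^1\|W_{\lambda^4T}\|^2\,\rmd T\le\frac1\varepsilon\int_{1-\varepsilon}^1\|F^\lambda_T\|^2\,\rmd T+\frac C{\varepsilon\lambda^4}.
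\]
Hence $\limsup_\lambda\|F_1^\lambda\|\le\|F_1^*\|$ by \eqref{eq:strong}. On the other hand, $\langle F_1^*,F^\lambda_1\rangle=\langle F_1^*,\sP F_1^\lambda\rangle\to\|F_1^*\|^2$. So $F_1^\lambda\to F_1^*$ in $L^2$. By \eqref{eq:scaled} the convergence also holds in $L^1$ with any polynomial weight, which gives \eqref{eq:main1} and \eqref{eq:main2}.

For two normalized initial states, unitarity gives $\||\hat\psi_t|^2-|\hat\psi'_t|^2\|_{L^1}\le2\|\psi_0-\psi_0'\|$. Thus \eqref{eq:main1} extends to all normalized $\psi_0\in L^2$.
\end{proof}

\subsection{Position}

We set
\[
(\alpha,\beta)=(\tfrac54,4)\ \text{ if }d=1,\qquad(\alpha,\beta)=(\tfrac98,3)\ \text{ if }d\ge2,
\]
so that $4\alpha=3+\beta/2$. These exponents have a simple interpretation. At time $t=\lambda^4$ the speed is of order $\lambda$, and the direction of motion changes on the time scale $\lambda^\beta$. A random walk with $\lambda^{4-\beta}$ steps of length $\lambda^{1+\beta}$ covers a distance of order $t^\alpha$.

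\begin{theorem}\label{thm:pos}
Let Assumption \ref{ass} hold, and let $\psi_0$ be a normalized Schwartz function. Then
\begin{equation}\label{eq:upper}
\EE\big[\||x|\psi_t\|^2\big]\le C(1+t)^{2\alpha},\qquad t\ge0,
\end{equation}
and
\begin{equation}\label{eq:lower}
\lim_{\varepsilon\downarrow0}\,\limsup_{t\to\infty}\,\EE\Big[\int_{|x|\le\varepsilon t^\alpha}|\psi_t(x)|^2\,\rmd x\Big]=0 .
\end{equation}
In particular $ct^{2\alpha}\le\EE[\||x|\psi_t\|^2]\le Ct^{2\alpha}$ for all large $t$.
\end{theorem}

\begin{proof}[Proof of \eqref{eq:upper}]
With $\mathsf p_j=-\ii\partial_j$ we have
\[
\sU(0,t')x_j\psi_{t'}-\sU(0,t)x_j\psi_t=2\int_t^{t'}\sU(0,s)\,\mathsf p_j\psi_s\,\rmd s=:\Xi(t,t').
\]
For $d=1$ the claim follows from Minkowski's inequality and \eqref{eq:b1}. Let $d\ge2$. By Minkowski's inequality over dyadic time intervals, it suffices to show
\begin{equation}\label{eq:incr}
\EE\big[\|\Xi(t,t')\|^2\big]\le C\lambda^9,\qquad 1\le t\le t'\le2t,\quad\lambda=t^{1/4}.
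\end{equation}

For $s\ge s'$, the field $\re\cW[\sU(s,s')\mathsf p_j\psi_{s'},\psi_s]$ is an admissible solution of \eqref{eq:wigner}. At $s=s'$ it equals $p_j\cW[\psi_{s'},\psi_{s'}]$. Its integral against $p_j\,\rmd x\,\rmd p$ is $\re\langle\mathsf p_j\psi_s,\sU(s,s')\mathsf p_j\psi_{s'}\rangle$. Proposition \ref{prop:closed} therefore gives
\begin{equation}\label{eq:Y}
\EE\big[\|\Xi(t,t')\|^2\big]=8\int_t^{t'}\!\!\int p_j\,\Pi Y_s\,\rmd p\,\rmd s,\qquad Y_s=\int_t^s\ee^{-(s-s')L}\,p_jW_{s'}\,\rmd s'.
\end{equation}
The function $Y$ is a regular solution with source $p_jW$, and $Y_t=0$.

Put $h=\Pi Y$. Since $\langle\sP h,p_j\sP f\rangle_n=0$, inequality \eqref{eq:P2} yields
\begin{align*}
|\langle h,p_jf\rangle_n|&\le\|h-\sP h\|_{n-3/2}\|f\|_{n+5/2}+\|h\|_n\|f-\sP f\|_{n+1}\\
&\le C\,\cD_n(Y)^{1/2}\|W\|_{n+5/2}+C\,\|Y\|_n\,\cD_{n+5/2}(W)^{1/2}.
\end{align*}
The last expression also dominates the other three terms in \eqref{eq:src1}. For even $n$, \eqref{eq:lyap} and Young's inequality now give
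\[
\tfrac\rmd{\rmd s}\Phi_n(Y)+c\,\cD_n(Y)\le C\Big(\lambda^{-4}\Phi_n(Y)+\one_{\{n>0\}}\|Y\|_{n-2}^2+\|W\|^2_{n+5/2}+\lambda^4\cD_{n+5/2}(W)\Big).
\]
By Theorem \ref{thm:bounds}, the integrals of the last two terms over $[t,2t]$ are at most $C\lambda^{2n+9-d}$. Gronwall's lemma and induction on $n$ lead to
\[
\sup_{s\in[t,2t]}\|Y_s\|_n^2+\int_t^{2t}\cD_n(Y_s)\,\rmd s\le C\lambda^{2n+9-d}.
\]

Finally take an even $n>(5+d)/2$. Splitting at $|p|=\lambda$ and using \eqref{eq:P2} once more, we get
\[
\Big|\int p_jh\,\rmd p\Big|=\Big|\int p_j(h-\sP h)\,\rmd p\Big|\le C\lambda^{(5+d)/2}\big(\cD_0(Y)^{1/2}+\lambda^{-n}\cD_n(Y)^{1/2}\big).
\]
The integral of the right-hand side over $[t,2t]$ is at most $C\lambda^{(5+d)/2}\lambda^2\lambda^{(9-d)/2}=C\lambda^9$. By \eqref{eq:Y} this proves \eqref{eq:incr}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:lower}]
Let $M\ge1$, $\lambda=t^{1/4}$ and $\xi=Mt^{-\alpha}e_1$. Write $U=W^\xi=h+w$ and $I=[t/2,t]$. We will show that
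\begin{equation}\label{eq:goal}
\lim_{M\to\infty}\limsup_{t\to\infty}\lambda^d\|U_t\|^2=0 .
\end{equation}
Below, $t$ is taken large depending on all other parameters, and no constant depends on $M$.

\emph{Step 1: A priori bounds.} By \eqref{eq:marg},
\begin{equation}\label{eq:dom}
|h_s|\le\tfrac12\big(f_s(\cdot+\xi/2)+f_s(\cdot-\xi/2)\big).
\end{equation}
So $\|h_s\|_n^2\le C(1+s)^{(2n-d)/4}$ for all $s\ge0$. By \eqref{eq:contr}, $\frac\rmd{\rmd s}\|U\|^2\le-2a_0(\|U\|^2-\|h\|^2)$, and hence $\|U_s\|^2\le C(1+s)^{-d/4}$. On $I$, \eqref{eq:lyap} and \eqref{eq:src2} give
\[
\tfrac\rmd{\rmd s}\Phi_0(U)\le-c\,\cD_0(U)+C|\xi|^2\lambda^{2-d}.
\]
Since $|\xi|^2\lambda^6=M^2\lambda^{-\beta}\le1$, we conclude that
\begin{equation}\label{eq:apr}
\sup_{s\in I}\|U_s\|^2+\int_I\cD_0(U_s)\,\rmd s\le C\lambda^{-d}.
\end{equation}

\emph{Step 2: Smoothing.} Fix $\varepsilon>0$. By \eqref{eq:dom} and the $L^2$-convergence in Theorem \ref{thm:mom}, there is $\eta_0\in C_c^\infty(\RR^d\setminus\{0\})$ with $0\le\eta_0\le1$ such that $\eta=\eta_0(\cdot/\lambda)$ satisfies
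\[
\|(1-\eta)h_s\|\le\varepsilon\lambda^{-d/2},\qquad s\in I .
\]
For $\delta\in(0,1)$ put $\ell=\delta\lambda$ and $q(s)=\langle\eta h_s,\theta_\ell*(\eta h_s)\rangle$. Then
\[
\big|\|h\|^2-q\big|\le4\|h\|\,\|(1-\eta)h\|+\|h\|\,\|\eta(h-\theta_\ell*h)\| .
\]
By \eqref{eq:P1}, the last norm is at most $C_\varepsilon\delta\lambda^2\cE_0(h)^{1/2}$. With \eqref{eq:apr} it follows that
\begin{equation}\label{eq:q1}
\frac{\lambda^d}{|I|}\int_I\big|\|U_s\|^2-q(s)\big|\,\rmd s\le C\varepsilon+C_\varepsilon\delta+C\lambda^{-4}.
\end{equation}

\emph{Step 3: A commutator estimate.} In this step constants may depend on $\varepsilon$ and $\delta$. Let $\kappa=p_1\theta_0$ and $\kappa_\ell=\ell^{-d}\kappa(\cdot/\ell)$, and define $\cT g=\eta\,(\kappa_\ell*(\eta g))$. This operator is bounded uniformly in $\lambda$ and antisymmetric, and $[p_1,\cT]g=\ell\,\eta\,(\theta_\ell*(\eta g))$. Hence $2\re\langle\cT h,p_1h\rangle=\ell q$.

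Let $g=\cT\tilde h$, with $\tilde h$ as in \eqref{eq:slow}. Then $g$ is supported in an annulus $c_1\lambda\le|p|\le C\lambda$, and $\|\nabla g\|_\infty\le C\lambda^{-1-d/2}\|U\|$. We claim that
\begin{equation}\label{eq:Eg}
\cE_0(g)\le C\lambda^{-\beta}\|U\|^2 .
\end{equation}
We use the upper bound in \eqref{eq:kernel}. As $\rho_1$ decays rapidly, the region $|k|>c_1\lambda$ contributes at most $C\lambda^{-4}\|g\|^2$. For $|k|\le c_1\lambda$ we use $|\nabla_kg|\le|k|\,\|\nabla g\|_\infty$ and
\[
\int_{c_1\lambda/2\le|p|\le C\lambda}\frac{|k|^2\,\rmd p}{1+4(p\cdot k)^2}\le\begin{cases}C\lambda^{-1},&d=1,\\ C|k|\lambda^{d-1},&d\ge2.\end{cases}
\]
This proves \eqref{eq:Eg}.

Now apply \eqref{eq:slow} with this $g$ and $S=-2\ii|\xi|p_1U$. We have $\|\tilde h-h\|\le C\|w\|$ and $\|\cR^*\cV g\|^2\le C\cE_0(g)$. Also $|\langle\cR^*\cV g,S\rangle|\le C|\xi|\,\|g\|_1\|w\|\le C|\xi|\lambda\|U\|\|w\|$. Therefore
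\[
\frac1{2\ii}\frac\rmd{\rmd s}\langle\cT\tilde h,\tilde h\rangle=\im\langle g,\partial_s\tilde h\rangle=-|\xi|\ell\,q+O\big((\lambda^{-\beta/2}+|\xi|\lambda)\,\|U\|\,\cD_0(U)^{1/2}\big).
\]
Integrating over $I$ and using \eqref{eq:apr} gives
\[
|\xi|\ell\,\Big|\int_Iq\,\rmd s\Big|\le C\lambda^{-d}\big(1+\lambda^{2-\beta/2}+|\xi|\lambda^3\big).
\]
Since $|\xi|\ell|I|=\frac12M\delta\lambda^{2-\beta/2}$ and $\beta\le4$, we arrive at
\begin{equation}\label{eq:q2}
\frac{\lambda^d}{|I|}\Big|\int_Iq\,\rmd s\Big|\le C_{\varepsilon,\delta}\big(M^{-1}+\lambda^{-2}\big).
\end{equation}

\emph{Step 4: Conclusion.} The norm $\|U_s\|$ is non-increasing. So \eqref{eq:q1} and \eqref{eq:q2} give
\[
\limsup_{t\to\infty}\lambda^d\|U_t\|^2\le C\varepsilon+C_\varepsilon\delta+C_{\varepsilon,\delta}M^{-1}.
\]
Letting $M\to\infty$, then $\delta\downarrow0$, and then $\varepsilon\downarrow0$ proves \eqref{eq:goal}.

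Let $\chi_t(M)=\int h_t\,\rmd p=\EE[\int\ee^{-\ii Mt^{-\alpha}x_1}|\psi_t|^2\,\rmd x]$. Splitting at $|p|=r\lambda$ and using Step 1 with $n=d$, we find
\[
|\chi_t(M)|\le C(r\lambda)^{d/2}\|U_t\|+Cr^{-d/2},\qquad r\ge1 .
\]
Hence $\limsup_t|\chi_t(M)|\to0$ as $M\to\infty$. Testing with the Fej\'er kernel gives the usual concentration bound
\[
\EE\Big[\int_{|x_1|\le\varepsilon t^\alpha}|\psi_t|^2\,\rmd x\Big]\le C\varepsilon\int_0^{1/\varepsilon}|\chi_t(M)|\,\rmd M .
\]
As $|\chi_t|\le1$, Fatou's lemma now yields \eqref{eq:lower}.
\end{proof}

\begin{remark}
Both theorems concern averages over the modulator. We do not prove almost sure versions, and we do not identify the limit law of $x/t^\alpha$. Boundedness of the potential and reversibility of $J$ are both used in Proposition \ref{prop:lyap}.
\end{remark}

\section{Deferred proofs}\label{S5}

\subsection{Proofs for Section \ref{S2}}

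\begin{proof}[Proof of Proposition \ref{prop:closed}]
Put $N_s(x,\cdot)=\cV^{\tau_xJ_s}\cW_s(x,\cdot)$. The integrated form of \eqref{eq:wigner} reads
\[
\cW_t(x,p)=\cW_{t_0}(x-2p(t-t_0),p)-\ii\int_{t_0}^tN_s(x-2p(t-s),p)\,\rmd s .
\]
We insert this in \eqref{eq:loc} and substitute $x\to x+2p(t-s)$ in the term belonging to time $s$. Admissibility justifies the use of Fubini's theorem. By the Markov property and Assumption \ref{ass}(i), the conditional expectation of $g(\tau_{x+2p(t-s)}J_t)$ given the past up to time $s$ is
\[
\big(\ee^{-(t-s)(A-2\ii p\cdot D)}g\big)(\tau_xJ_s).
\]
The operator $\cV^{\tau_xJ_s}$ depends on the path only through $\tau_xJ_s$, so the localization of $N_s$ is $\cV W^\xi_s$. With $L_0=A+\ii K+2\ii\xi\cdot p$ we obtain
\[
W^\xi_t=\ee^{-(t-t_0)L_0}W^\xi_{t_0}-\ii\int_{t_0}^t\ee^{-(t-s)L_0}\,\cV W_s^\xi\,\rmd s .
\]
By admissibility, $W^\xi$ is locally bounded in each $\cH_n$. Since $\cV$ is bounded, this equation has only one such solution, namely the one given by the semigroup.
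\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poinc}]
By \eqref{eq:kernel},
\begin{equation}\label{eq:Elow}
\cE_n(h)\ge c\iint_{|p-p'|\le k_0}\jp p^{2n}\,\frac{|h(p)-h(p')|^2}{1+(|p|^2-|p'|^2)^2}\,\rmd p\,\rmd p' .
\end{equation}

Let $|z|\le k_0/2$. We average the inequality
\[
|h(p+z)-h(p)|^2\le2|h(p+z)-h(p')|^2+2|h(p')-h(p)|^2
\]
over $|p'-p|\le k_0/2$. For $|p|\le2r$ the denominators in \eqref{eq:Elow} that occur are at most $Cr^2$. So
\[
\int_{|p|\le2r}|h(p+z)-h(p)|^2\,\rmd p\le Cr^2\cE_0(h).
\]
A shift of length at most $\ell$ is a composition of at most $C\ell$ such shifts. The triangle inequality and averaging against $\theta_\ell$ give \eqref{eq:P1}.

For \eqref{eq:P2} let $d\ge2$. Let $\Sigma$ be the shell $\{r<|p|\le2r\}$ with $r\in\{2,4,8,\dots\}$, or the ball $\{|p|\le2\}$, in which case we put $r=1$. For $p\in\Sigma$ the set
\[
B(p)=\big\{p':|p'-p|\le k_0/2,\ \big||p'|^2-|p|^2\big|\le1\big\}
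\]
has volume at least $c/r$, as one sees in polar coordinates. Write
\[
\cE_\Sigma=\int_\Sigma\int|h(p)-h(p')|^2\,\one_{\{|p-p'|\le k_0,\ ||p|^2-|p'|^2|\le1\}}\,\rmd p'\,\rmd p .
\]
Let $O\in SO(d)$ satisfy $\|O-\mathrm{Id}\|\le k_0/(4r)$. Every $p'\in B(p)$ is then within distance $k_0$ of $Op$, and $|Op|=|p|$. Averaging over $p'\in B(p)$ as above gives
\[
\int_\Sigma|h(Op)-h(p)|^2\,\rmd p\le Cr\,\cE_\Sigma .
\]
Every element of $SO(d)$ is a product of at most $Cr$ such rotations, and these preserve $\Sigma$. So the same integral is at most $Cr^3\cE_\Sigma$ for all $O\in SO(d)$. Averaging over $O$ yields $\int_\Sigma|h-\sP h|^2\,\rmd p\le Cr^3\cE_\Sigma$. It remains to multiply by $r^{2n-3}$, sum over the shells and use \eqref{eq:Elow}.
\end{proof}

\subsection{Proofs for Section \ref{S3}}

\begin{proof}[Proof of Proposition \ref{prop:lyap}]
A source adds $2\re\Phi(U,S)$ to the derivative of any bounded Hermitian form $\Phi$. We may therefore compute all derivatives with $S=0$. By \eqref{eq:blocks}, $\|\dot h\|_j\le C\|w\|_j$ for every $j$. We write $\cB h=-\ii\cR\cV h$, so that $\cE_n(h)=\|A^{1/2}\cB h\|_n^2$.

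\emph{Step 1: Producing the collision form.} Let $Q_n(U)=\re\langle A\cB h,\cR w\rangle_n$. Then $|Q_n(U)|\le C\|h\|_n\|w\|_n$. By \eqref{eq:blocks},
\begin{equation}\label{eq:Qn}
\begin{split}
\dot Q_n&=\re\langle A\cB\dot h,\cR w\rangle_n+\re\langle A\cB h,\cB h-w-\ii\cR\cV w\rangle_n\\
&\ge\tfrac12\cE_n(h)-C\|A^{1/2}w\|_n^2 .
\end{split}
\end{equation}
For small $\epsilon>0$, the form $\Phi_0(U)=\|U\|^2-\epsilon Q_0(U)$ is therefore equivalent to $\|U\|^2$ and satisfies \eqref{eq:lyap}.

If $S=-2\ii\xi\cdot p\,U$, then $\re\langle U,S\rangle=0$. The two terms that come from $Q_0$ are at most $C|\xi|\|h\|_1\|w\|$, because $A\cB$ is bounded on $\cH_1$ and $\cR$ commutes with $p$. This proves \eqref{eq:src2}.

\emph{Step 2: The commutator with the weight.} Let $n\ge2$ be even, and let $\cC_n=\ii[\cV,\jp p^{2n}]$. This operator is symmetric, and $\Pi\cC_n\Pi=0$. Hence
\begin{equation}\label{eq:Nn}
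\tfrac\rmd{\rmd t}\|U\|_n^2=-2\|A^{1/2}w\|_n^2+2\re\langle\cC_nh,w\rangle+\langle w,\cC_nw\rangle .
\end{equation}
In the variable $y$, $\cC_n$ is a differential operator of order $2n-1$ whose coefficients have bounded derivatives. Thus
\begin{equation}\label{eq:ww}
|\langle w,\cC_nw\rangle|\le C\|w\|_n\|w\|_{n-1}\le C\|w\|_n^{3/2}\|w\|_{n-2}^{1/2}.
\end{equation}

Put $p_\pm=p\pm k/2$. By \eqref{eq:Vh}, $(\cC_nh)(\cdot,p)=-\ii\,\gamma(p,D)v$, where
\[
\gamma(p,k)=\big(\jp{p_+}^{2n}-\jp p^{2n}\big)h(p_+)-\big(\jp{p_-}^{2n}-\jp p^{2n}\big)h(p_-).
\]
We have $\big||p_\pm|^2-|p|^2\big|\le|\nu|+|k|^2$. The mean value theorem and Peetre's inequality then give
\[
\big|\jp{p_\pm}^{2n}-\jp p^{2n}\big|\le C(1+|\nu|)\,\jp k^{2n}\jp p^n\jp{p_\pm}^{n-2}.
\]
Now $(1+|\nu|)^2\le C(a^2+\nu^2)$ on the support of $m$, and $\int a\jp k^{4n}\rmd m<\infty$. Consequently
\begin{equation}\label{eq:gain}
\|A^{1/2}\cR^*\cC_nh\|_{-n}^2=\iint\jp p^{-2n}\frac{a\,|\gamma|^2}{a^2+\nu^2}\,\rmd m\,\rmd p\le C\|h\|_{n-2}^2 .
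\end{equation}
This is where the second power of $p$ is gained.

Both $\gamma$ and $\nabla_kh$ are odd in $k$, and $m$ is symmetric in $k$. So
\[
\langle\cC_nh,\cB h\rangle=-\iint\frac{\bar\gamma\,\nabla_kh}{a+\ii\nu}\,\rmd m\,\rmd p=-\iint\frac{a\,\bar\gamma\,\nabla_kh}{a^2+\nu^2}\,\rmd m\,\rmd p .
\]
By \eqref{eq:gain} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ff}
|\langle\cC_nh,\cB h\rangle|\le C\|h\|_{n-2}\,\cE_n(h)^{1/2}.
\end{equation}

\emph{Step 3: The functional.} Let $G_n(U)=2\re\langle\cC_nh,\cR w\rangle$. By \eqref{eq:gain}, $|G_n(U)|\le C\|h\|_{n-2}\|w\|_n$. By \eqref{eq:blocks},
\[
\dot G_n=-2\re\langle\cC_nh,w\rangle+2\re\Big(\langle\cR^*\cC_n\dot h,w\rangle-\langle\cR^*\cC_nh,\ii\cV w\rangle+\langle\cC_nh,\cB h\rangle\Big).
\]
The first term cancels the middle term in \eqref{eq:Nn}. By \eqref{eq:gain} and \eqref{eq:ff}, the remaining terms are at most $C\|U\|_{n-2}\,\cD_n(U)^{1/2}$.

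We combine this with \eqref{eq:Qn}, \eqref{eq:Nn} and \eqref{eq:ww}. For small $\epsilon>0$, Young's inequality gives
\[
\tfrac\rmd{\rmd t}\big(\|U\|_n^2+G_n-\epsilon Q_n\big)\le-c\,\cD_n(U)+C\|U\|_{n-2}^2 .
\]
Moreover $|G_n|+\epsilon|Q_n|\le\frac12\|U\|_n^2+C\|U\|^2$, by interpolation. For a sufficiently large constant $C_2$, the form
\[
\Phi_n(U)=\|U\|_n^2+G_n(U)-\epsilon Q_n(U)+C_2\Phi_0(U)
\]
is therefore equivalent to $\|U\|_n^2$ and satisfies \eqref{eq:lyap}. Finally, $G_n$, $Q_n$ and $Q_0$ only couple the range of $\Pi$ with its kernel. This gives \eqref{eq:src1}.
\end{proof}

\end{document}
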